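# Uniqueness for nonlocal and local $p$-Laplace equations with measure data in the Heisenberg group and in Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet problem for the fractional $p$-subLaplacian in the Heisenberg group when the right-hand side is an arbitrary finite signed measure. For all $s\in(0,1)$ and $p\in(1,\infty)$ we prove that the solution obtained as a limit of approximations is unique, and that it depends continuously and monotonically on the measure. The only regularity estimate used is the weak Harnack inequality.

The proof also covers $s=1$, in Euclidean space and in every Carnot group. In particular, the renormalized solution of $-\Delta_pu=\mu$ with zero boundary values is unique for every finite measure $\mu$.

**Keywords.** Measure data · uniqueness · weak Harnack inequality · Heisenberg group · fractional $p$-Laplacian · renormalized solutions

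## 1. Introduction

Let $\Omega$ be a bounded open subset of the Heisenberg group $\mathbb H^n$. Fix $s\in(0,1)$, $p>1$ and $g\in W^{s,p}(\mathbb H^n)$. We consider the problem
$$
\begin{cases}\mathcal Lu=\mu&\text{in }\Omega,\\ u=g&\text{outside }\Omega,\end{cases}\tag{1.1}
$$
where $\mu$ is a finite signed Borel measure on $\Omega$ and
$$
\mathcal Lu(\xi)=P.V.\int_{\mathbb H^n}\frac{|u(\xi)-u(\eta)|^{p-2}(u(\xi)-u(\eta))}{d_{\rm o}(\eta^{-1}\circ\xi)^{Q+sp}}\,d\eta .\tag{1.2}
$$
Here $d_{\rm o}$ is a homogeneous norm and $Q=2n+2$. The equation is always understood in the weak form (2.3).

For bounded data the basic theory is in place. Boundedness and Hölder continuity were proved by Manfredini, Palatucci, Piccinini and Polidoro [MPPP23]. Harnack and weak Harnack inequalities were proved by Palatucci and Piccinini [PP22], who proposed them as a basis for a nonlinear nonlocal theory in $\mathbb H^n$. Viscosity solutions and parabolic equations are treated in [MT26, Kar26]. For recent Euclidean progress on gradient regularity and boundary Harnack inequalities, see [GJS25, Nys26].

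A potential theory must also admit measures as data, and its first question is whether a measure determines its potential. Following Boccardo and Gallouët [BG89], and Kuusi, Mingione and Sire [KMS15] in the nonlocal case, solutions are built by approximation.

We say that $\mu_j\to\mu$ *tightly* if $\int\varphi\,d\mu_j\to\int\varphi\,d\mu$ for every $\varphi\in C_c(\Omega)$, and
$$
\sup_j|\mu_j|(\Omega)<\infty,\qquad \inf_{E\subset\Omega\text{ compact}}\ \sup_j|\mu_j|(\Omega\setminus E)=0 .
$$

**Definition 1.1.** A function $u$ is a *SOLA* (solution obtained as a limit of approximations) to (1.1) if it is the a.e. limit of functions $u_j\in g+W_0^{s,p}(\Omega)$ such that $\mathcal Lu_j=\mu_j$ in $\Omega$, where the $\mu_j$ are finite measures converging tightly to $\mu$.

We do not require $|\mu_j|\to|\mu|$, so the approximations may oscillate and cancel.

Whether the limit depends on the approximation is a long-standing question, already for the $p$-Laplacian in $\mathbb R^n$. In the local theory, uniqueness is known in the following cases:

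- linear equations, by duality [Sta65];
- integrable data, and more generally measures that do not charge sets of zero capacity [BBG95, Dal96, BGO96, KX96];
- the conformal case $p=n$ [GIS97, DHM00], and the elementary case $p>n$;
- Dirac masses, for the $p$-Laplacian itself [KV86], and in Ahlfors regular spaces at the conformal exponent [BCZ22].

For general measures, Dal Maso, Murat, Orsina and Prignet [DMOP99] constructed renormalized solutions. They proved that two of them coincide under additional assumptions on their difference. See also [TW02, PV23]. In the nonlocal Euclidean setting, existence and potential estimates are in [KMS15], and entropy solutions with integrable data are studied in [AAB19]. To our knowledge, uniqueness for general measures has remained open in both settings.

Our main result is the following.

**Theorem 1.2 (Nonlocal uniqueness).** *Let $s\in(0,1)$ and $p\in(1,\infty)$. For every finite signed measure $\mu$ on $\Omega$ and every $g\in W^{s,p}(\mathbb H^n)$, problem (1.1) has exactly one SOLA $S(\mu,g)$. It solves the equation in the sense of distributions. Moreover:*

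1. *if $\mu_j\to\mu$ tightly, then $S(\mu_j,g)\to S(\mu,g)$ in measure;*
2. *if $\mu\le\mu'$ and $g\le g'$, then $S(\mu,g)\le S(\mu',g')$.*

*The same holds in $\mathbb R^n$, for $sp<n$ and any symmetric measurable kernel comparable to $|\xi-\eta|^{-n-sp}$.*

No regularity of $\partial\Omega$ is assumed. Tightness cannot be dropped. If $sp<Q$ and $\Omega$ is a punctured ball, data concentrating at the puncture tend to zero in $\mathcal D'(\Omega)$, while the solutions tend to a nonzero function.

The argument applies equally when $s=1$. Let $\mathbb G$ be a Carnot group of homogeneous dimension $Q\ge2$, for instance $\mathbb H^n$ or $\mathbb R^n$, and let
$$
\mathcal Lu=-\operatorname{div}_{\mathbb G}\mathcal A(\xi,\nabla_{\mathbb G}u).\tag{1.3}
$$
We assume that $\mathcal A$ is measurable in $\xi$. We also assume that, for all $t\in\mathbb R$ and all vectors $y,y'$,
$$
\begin{aligned}
\mathcal A(\xi,ty)&=|t|^{p-2}t\,\mathcal A(\xi,y),\\
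(\mathcal A(\xi,y)-\mathcal A(\xi,y'))\cdot(y-y')&\ge\Lambda^{-1}(|y|+|y'|)^{p-2}|y-y'|^2,\\
|\mathcal A(\xi,y)-\mathcal A(\xi,y')|&\le\Lambda(|y|+|y'|)^{p-2}|y-y'| .
\end{aligned}\tag{1.4}
$$
This includes the $p$-Laplacian and the $p$-subLaplacian with measurable, uniformly elliptic coefficients.

**Theorem 1.3 (Local uniqueness).** *Let $p\in(1,\infty)$ and let $\Omega\subset\mathbb G$ be bounded and open. All the conclusions of Theorem 1.2 hold, with $s=1$, for the operators (1.3)–(1.4).*

**Corollary 1.4 (Renormalized solutions).** *Let $\Omega\subset\mathbb R^n$ be bounded and open, let $1<p\le n$, and assume (1.4). For every finite signed measure $\mu$, the problem*
$$-\operatorname{div}\mathcal A(x,\nabla u)=\mu\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega$$
*has exactly one renormalized solution in the sense of [DMOP99].*

Write $T_k(t)=\max\{-k,\min\{t,k\}\}$. The next statement says that a superharmonic function is determined by its Riesz measure. See [HKM06, KKP17] for background on such functions.

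**Corollary 1.5 (Potentials and Green functions).** *Let $\mathcal L$ be as in Theorem 1.2 or Theorem 1.3, and let $\mu\ge0$ be finite. There is at most one nonnegative $u\in L^{p-1}(\Omega)$, extended by zero, such that:*

- *$T_k(u)\in W_0^{s,p}(\Omega)$ is a weak supersolution for every $k>0$;*
- *$u$ is bounded outside a compact subset of $\Omega$;*
- *$\mathcal Lu=\mu$ in the sense of distributions.*

*In particular, the Green function with a given pole is unique.*

The difficulty is that the natural test function, a truncation of the difference $u-v$ of two solutions, has no meaning where $u=v=\infty$. That set may carry all of $\mu$. Cutting off at height $k$ leaves a flux term which is bounded, but not obviously small. We show that it tends to zero in three steps.

First, we dominate $|u|$ and $|v|$ by one supersolution $Z$. A Picone-type inequality shows that $a=u/Z$ and $b=v/Z$ vary more and more slowly as $Z\to\infty$. The fluxes of $u$ and $v$ across high levels of $Z$ are therefore close to $|a|^{p-2}a$ and $|b|^{p-2}b$ times the flux of $Z$.

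Second, the weak Harnack inequality says that $Z^q$ is locally a Muckenhoupt $A_1$ weight for some $q>p-1$. Because $q$ exceeds $p-1$, slowly varying functions can be used to test the difference of the two equations.

Third, testing with $a-b$ forces the two fluxes to agree.

The first step adapts the Picone identity [AH98, BF14]. The second is inspired by the use of Hodge decompositions in [GIS97] and of Muckenhoupt weights in [BDS16]. The compactness arguments of Section 3 follow [BG89, BBG95].

*Further developments.* We leave the following questions open.

- The Picone step uses the homogeneity and the quantitative monotonicity in (1.4). General Leray–Lions operators are not covered.
- We obtain no explicit modulus of continuity for the map $\mu\mapsto S(\mu,g)$.
- We do not treat unbounded domains or parabolic equations.

*Organization of the paper.* Section 2 introduces a notation common to the nonlocal and local cases. Section 3 contains the weak Harnack inequality and the compactness results. The theorems are proved in Section 4. Three steps need a separate argument when $s=1$. They are given in Section 5, together with the proofs of the corollaries.

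## 2. Preliminaries

The letter $c$ denotes a positive constant that may change from line to line. It may depend on the data and on fixed sets and cut-off functions. Unless stated otherwise, it does not depend on approximation indices or truncation levels. We set $p'=p/(p-1)$ and $J(t)=|t|^{p-2}t$.

### 2.1. The Heisenberg group

The group $\mathbb H^n$ is $\mathbb R^{2n+1}$ with the law
$$(x,y,t)\circ(x',y',t')=(x+x',\,y+y',\,t+t'+2\langle y,x'\rangle-2\langle x,y'\rangle)$$
and the dilations $\Phi_\lambda(x,y,t)=(\lambda x,\lambda y,\lambda^2t)$. Every homogeneous norm is comparable to $|\xi|_{\mathbb H^n}=((|x|^2+|y|^2)^2+t^2)^{1/4}$. The function $d(\xi,\eta)=|\eta^{-1}\circ\xi|_{\mathbb H^n}$ is a distance.

From now on $\mathbb G$ is the group in either theorem, $d$ is a left-invariant homogeneous distance on it, and $B_r(\xi)$ are the corresponding balls. Thus $|B_r(\xi)|=cr^Q$. We write $\mathcal M$ for the centered Hardy–Littlewood maximal operator.

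### 2.2. The fractional framework

We use a measure space $(\mathcal X,m)$ and a gradient $D$, defined as follows.

- If $s<1$, then $\mathcal X=\mathbb G\times\mathbb G$ and $dm=K\,d\xi\,d\eta$, where $K\approx d(\xi,\eta)^{-Q-sp}$ is the kernel. We set $Du(\xi,\eta)=u(\xi)-u(\eta)$ and $\mathcal A=J$. The *endpoints* of $(\xi,\eta)$ are $\xi$ and $\eta$.
- If $s=1$, then $\mathcal X=\mathbb G$, $m$ is Lebesgue measure and $D=\nabla_{\mathbb G}$. Both endpoints of $\xi$ are $\xi$ itself. We omit $\xi$ from the notation for $\mathcal A$.

Let $\mathcal X_U$ be the set of elements of $\mathcal X$ with at least one endpoint in $U$. Let $\bar\varphi$ be the mean of the two endpoint values of $\varphi$. Then
$$D(\varphi\psi)=\bar\varphi\,D\psi+\bar\psi\,D\varphi.\tag{2.1}$$

The function $J$ also satisfies (1.4). In both cases we therefore have $\mathcal A(y)\cdot y\ge c^{-1}|y|^p$ and $|\mathcal A(y)|\le c|y|^{p-1}$. Put $\bar p=\max\{2,p\}$ and $\theta=\min\{1,p-1\}$. If $|y|,|y'|\le H$, then
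$$
\begin{aligned}
(\mathcal A(y)-\mathcal A(y'))\cdot(y-y')&\ge c^{-1}H^{p-\bar p}|y-y'|^{\bar p},\\
|\mathcal A(y)-\mathcal A(y')|&\le cH^{p-1-\theta}|y-y'|^\theta .
\end{aligned}\tag{2.2}
$$

The space $W^{s,p}(\mathbb G)$ consists of the $u\in L^p(\mathbb G)$ with $Du\in L^p(m)$. The closure of $C_c^\infty(\Omega)$ in it is $W_0^{s,p}(\Omega)$. The equation $\mathcal Lu=\mu$ means
$$
\mathcal E(u,\varphi):=\int_{\mathcal X}\mathcal A(Du)\cdot D\varphi\,dm=\int_\Omega\varphi\,d\mu\qquad\text{for all }\varphi\in C_c^\infty(\Omega),\tag{2.3}
$$
with an absolutely convergent integral. A *weak supersolution* is a function $u\in W^{s,p}(\mathbb G)$ with $\mathcal E(u,\varphi)\ge0$ for all nonnegative $\varphi\in C_c^\infty(\Omega)$.

### 2.3. Classical technical tools

We use the following standard facts.

**(a)** There is $\kappa>1$ such that $\|\varphi\|_{L^{\kappa p}(\Omega)}\le c\|D\varphi\|_{L^p(m)}$ on $W_0^{s,p}(\Omega)$. The embedding of this space into $L^p(\Omega)$ is compact. For the fractional Sobolev inequality in $\mathbb H^n$ see [MPPP23, Section 2]; when $sp\ge Q$ one first lowers $s$.

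**(b)** The space $W_0^{s,p}(\Omega)$ is stable under composition with Lipschitz functions vanishing at $0$. It contains every element of $W^{s,p}(\mathbb G)$ with compact support in $\Omega$. Each bounded element is a limit of test functions with the same bound. Hence, if $u\in W^{s,p}(\mathbb G)$ and $\mathcal Lu=\mu$, then
$$|\mathcal E(u,\varphi)|\le|\mu|(\Omega)\,\|\varphi\|_\infty\qquad\text{for }\varphi\in W_0^{s,p}(\Omega)\cap L^\infty.\tag{2.4}$$

**(c)** For $f\in L^\infty(\Omega)$ there is a unique $u\in g+W_0^{s,p}(\Omega)$ with $\mathcal Lu=f$. It is nondecreasing in $f$ and $g$, and it changes sign when both do.

## 3. The weak Harnack inequality and compactness

We need the following known result. What matters is that the exponent is larger than $p-1$.

**Theorem 3.1 (Weak Harnack inequality).** *There is $q_0>p-1$ with the following property. For every $U\Subset\Omega$ there are $r_U,c>0$ such that every weak supersolution $z$ in $\Omega$ that is nonnegative in $\mathbb G$ satisfies*
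$$
\Big(\frac1{|B_r|}\int_{B_r(\xi)}z^{q_0}\Big)^{1/q_0}\le c\operatorname*{ess\,inf}_{B_r(\xi)}z\qquad\text{for }\xi\in U,\ r\le r_U .
$$

For (1.2) this is [PP22, Theorem 1.2] with $f=0$; the tail term vanishes since $z\ge0$. For the Euclidean kernels it is [DKP14, Theorem 1.2]. For $s=1$ it is the classical outcome of Moser's iteration: see [HKM06, Theorem 3.59] in $\mathbb R^n$ and [CDG93, TW02] in the subelliptic setting.

**Lemma 3.2 (Compactness).** *Let $u_j\in g+W_0^{s,p}(\Omega)$ solve $\mathcal Lu_j=\mu_j$, where $\sup_j|\mu_j|(\Omega)<\infty$. Put $w_j=u_j-g$.*

*(i) If $\beta$ is bounded, nondecreasing and $1$-Lipschitz with $\beta(0)=0$, then*
$$\int|D\beta(w_j)|^p\,dm\le c\,(1+\|\beta\|_\infty).$$
*Moreover, $\sup_j\int_\Omega|w_j|^t<\infty$ for $0<t<\kappa(p-1)$.*

*(ii) Along a subsequence, $u_j\to u$ a.e. and $Du_j\to Du$ $m$-a.e., with $u$ finite a.e. When $s=1$, $Du$ is the generalized gradient, defined by $DT_k(u-g)=\mathbf 1_{\{|u-g|<k\}}(Du-Dg)$.*

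*(iii) Along this subsequence, for every $\zeta\in C_c^\infty(\Omega)$,*
$$\sup_j\int|Du_j|^{p-1}|D\zeta|\,dm<\infty,\qquad\int|\mathcal A(Du_j)-\mathcal A(Du)|\,|D\zeta|\,dm\to0.$$

*(iv) If $u$ and $v$ are two such limits, with the same $g$, and $Du=Dv$ a.e., then $u=v$.*

*Proof.* (i) We have $D\beta(w_j)=\lambda Dw_j$ for a function $0\le\lambda\le1$. Young's inequality gives
$$\mathcal A(Du_j)\cdot Dw_j\ge c^{-1}|Dw_j|^p-c|Dg|^p.$$
Hence (2.4) with $\varphi=\beta(w_j)$ yields $\int\lambda|Dw_j|^p\,dm\le c(1+\|\beta\|_\infty)$. This proves the first claim, since $\lambda^p\le\lambda$. Taking $\beta=T_k$ and using (a), we get
$$|\{|w_j|\ge k\}|\le ck^{-\kappa(p-1)}\qquad(k\ge1),\tag{3.1}$$
which proves the second.

(ii) For each $k$ the sequence $T_k(w_j)$ is precompact in $L^p(\Omega)$. Together with (3.1), this gives a subsequence converging a.e. to a finite limit. If $s<1$, the convergence of $Du_j$ follows at once. For $s=1$ see Section 5.1.

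(iii) Let $Y_j$ be the larger endpoint value of $1+|w_j|$. By (i),
$$\int_{\{Y_j\le k\}}|Du_j|^p\,dm\le ck\qquad(k\ge1).$$
Fix $p-1<t<t'<\kappa(p-1)$. Summing over dyadic levels gives $\int|Du_j|^pY_j^{-t/(p-1)}\,dm\le c$.

The measure $d\nu=|D\zeta|^p\,dm$ is finite, and its images under the endpoint maps have bounded densities. Thus $\int Y_j^{t'}d\nu\le c$. For every measurable $A\subset\mathcal X$, Hölder's inequality gives
$$
\int_A|Du_j|^{p-1}|D\zeta|\,dm\le c\Big(\int_AY_j^t\,d\nu\Big)^{1/p}\le c\,\nu(A)^{(1-t/t')/p}.
$$
Vitali's theorem for the measure $\nu$ now proves (iii).

(iv) If $s<1$, then $u-v$ is constant and vanishes outside $\Omega$. For $s=1$ see Section 5.1. ∎

We call $f\in C_c^\infty(\Omega)$ an *$\varepsilon$-regularization* of $\mu$ if
$$\int\varphi f=\iint\varphi(\eta\circ\xi)\,\rho(\eta)\,\vartheta(\xi)\,d\eta\,d\mu(\xi)\qquad\text{for all continuous }\varphi,$$
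where $\rho$ is a smooth probability density supported in $B_\varepsilon(0)$, and $\vartheta\in C_c^\infty(\Omega;[0,1])$ satisfies $\int(1-\vartheta)\,d|\mu|\le\varepsilon$.

Note that $\eta\circ\xi\to\xi$ uniformly in $\xi\in\Omega$ as $\eta\to0$. Consequently, if $\mu_j\to\mu$ tightly and $f_j$ is an $\varepsilon_j$-regularization of $\mu_j$ with $\varepsilon_j\to0$, then $f_j\to\mu$ tightly.

From now on we write $T=\tanh$. By strict monotonicity,
$$(\mathcal A(Du)-\mathcal A(Dv))\cdot DT(u-v)\ge0,\quad\text{with equality only where }Du=Dv.\tag{3.2}$$

**Lemma 3.3.** *In Definition 1.1 one may take $\mu_j\in C_c^\infty(\Omega)$.*

*Proof.* Let $u'\in g+W_0^{s,p}(\Omega)$ solve $\mathcal Lu'=\mu'$, where $\mu'$ is a finite measure. By a diagonal argument, it suffices to find $\varepsilon$-regularizations $f_\varepsilon$ of $\mu'$ whose solutions $u_\varepsilon$ converge to $u'$ in measure.

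Choose $\vartheta$ as above. The functional $\varphi\mapsto\mathcal E(u',\vartheta\varphi)$ is continuous on the reflexive space $W^{s,p}(\mathbb G)$. Left translations act strongly continuously on this space. Hence the mollifications of $\vartheta\mu'$ converge weakly to this functional, and by Mazur's lemma convex combinations of them converge in norm. We obtain an $\varepsilon$-regularization $f_\varepsilon$ such that
$$
\Big|\mathcal E(u',\varphi)-\int f_\varepsilon\varphi\Big|\le\varepsilon\big(\|\varphi\|_\infty+\|\varphi\|_{W^{s,p}}\big)\qquad\text{for }\varphi\in W_0^{s,p}(\Omega)\cap L^\infty .
$$

Take $\varphi=T(u_\varepsilon-u')$. Its norm is bounded by Lemma 3.2(i), applied with $u'$ in place of $g$. Therefore
$$\int(\mathcal A(Du_\varepsilon)-\mathcal A(Du'))\cdot DT(u_\varepsilon-u')\,dm\to0.$$
By Fatou's lemma, (3.2) and Lemma 3.2(ii),(iv), every subsequential limit of $u_\varepsilon$ equals $u'$. ∎

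## 4. Proofs of the uniqueness theorems

### 4.1. Slowly varying test functions

Fix open sets $V\Subset U\Subset\Omega$ and exponents $p-1<q<q_1$. Let $Z\ge1$ be a measurable, a.e. finite function on $\mathbb G$ such that
$$\mathcal M(Z^{q_1})\le cZ^{q_1}\quad\text{a.e. in }U.\tag{4.1}$$
By Jensen's inequality the same holds with $q$ in place of $q_1$. Let $Z^*$ be the larger endpoint value of $Z$, and set
$$\|F\|_Z=\Big(\int_{\mathcal X_U}|F|^p(Z^*)^q\,dm\Big)^{1/p}.$$

**Lemma 4.1.** *There is a bounded linear operator $\mathcal R:L^p(\mathcal X_U,m)\to W_0^{s,p}(U)$ such that:*

*(i) $\mathcal R(D\varphi)=\varphi$ whenever $\varphi\in W^{s,p}(\mathbb G)$ vanishes outside $V$;*

*(ii) if $\|F\|_Z<\infty$, then $\|D\mathcal RF\|_Z\le c\|F\|_Z$, and $D\mathcal RF$ is a $\|\cdot\|_Z$-limit of gradients of functions in $C_c^\infty(U)$.*

*Proof.* We treat $s<1$. For $s=1$ see Section 5.1.

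Choose $\chi\in C_c^\infty(U)$ with $\chi=1$ on $V$. Choose $\delta>0$ so that $B_\delta(\xi)\subset U$ for all $\xi\in\operatorname{supp}\chi$. Let $\rho$ be a smooth probability density supported in $B_1(0)$. For $j\ge1$ put
$$r_j=2^{-j}\delta,\qquad\rho_j(\xi,\eta)=r_j^{-Q}\rho\big(\Phi_{1/r_j}(\eta^{-1}\circ\xi)\big).$$
Put $r_0=\operatorname{diam}U$, and let $\rho_0(\xi,\eta)=\rho_0(\eta)$ be a smooth probability density supported in $U\setminus\overline V$. Define
$$
\psi_j(\xi)=\chi(\xi)\iint_{U\times U}\rho_{j+1}(\xi,\eta)\,\rho_j(\xi,\eta')\,F(\eta,\eta')\,d\eta\,d\eta',\qquad\mathcal RF=\sum_{j\ge0}\psi_j .
$$
Each $\psi_j$ belongs to $C_c^\infty(U)$.

If $F=D\varphi$ with $\varphi$ as in (i), then $\psi_j=\chi(\varphi_{j+1}-\varphi_j)$, where $\varphi_j=\int\rho_j(\cdot,\eta)\varphi(\eta)\,d\eta$. Since $\varphi_0=0$ and $\varphi_j\to\varphi$ in $L^p$, this proves (i).

For the estimates, put $\omega=Z^q$ and
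$$G_j(\xi)=\mathbf 1_U(\xi)\,r_j^{-2Q}\iint_{(B_{2r_j}(\xi)\cap U)^2}|F|,\qquad N_j=r_j^{-s}\|G_j\|_{L^p(\omega\,d\xi)}.$$
By (4.1), $\int_{B_r(\eta)}\omega\le cr^Q\omega(\eta)$ for a.e. $\eta\in U$ and all $r>0$. Jensen's inequality and Fubini's theorem then give
$$
N_j^p\le c\,r_j^{-Q-sp}\iint_{\{\eta,\eta'\in U,\ d(\eta,\eta')<4r_j\}}|F(\eta,\eta')|^p\,\omega(\eta)\,d\eta\,d\eta' .
$$
Summing the geometric series in $j$, we obtain $\sum_jN_j^p\le c\|F\|_Z^p$.

The size and Lipschitz bounds of the kernels give
$$|D\psi_j(\xi,\eta)|\le c\min\{1,d(\xi,\eta)/r_j\}\,\big(G_j(\xi)+G_j(\eta)\big).$$
For $i\in\mathbb Z$ let $A_i=\{2^{-i-1}\le d(\xi,\eta)<2^{-i}\}$. We use $(Z^*)^q\le\omega(\xi)+\omega(\eta)$, and (4.1) once more, to get
$$
\begin{aligned}
\|\mathbf 1_{A_i}D\psi_j\|_Z^p&\le c\min\{1,2^{j-i}\}^p\,2^{i(Q+sp)}\int_UG_j(\xi)^p\int_{B_{2^{-i}}(\xi)}\big(\omega(\xi)+\omega(\eta)\big)\,d\eta\,d\xi\\
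&\le c\min\big\{2^{(i-j)s},\,2^{-(i-j)(1-s)}\big\}^pN_j^p .
\end{aligned}
$$
The last minimum is summable in $i-j$, because $0<s<1$. Young's inequality for sequences gives
$$\Big\|D\sum_{j\in I}\psi_j\Big\|_Z^p\le c\sum_{j\in I}N_j^p$$
for every finite set $I$. This proves (ii). The case $Z\equiv1$ shows that $\mathcal R$ is well defined and bounded. ∎

Let $\mathcal S$ be the class of bounded functions $\varphi$ such that $D\varphi\in L^p(\mathcal X_U,m)$ and
$$
e_\varphi(k):=k^{p-1}\int_{\mathcal X_U\cap\{Z^*>k\}}|D\varphi|^p\,dm\longrightarrow0\qquad\text{as }k\to\infty .
$$
When $s=1$ we require $D\varphi$ to be the weak gradient of $\varphi$ in $U$. By (2.1), $\mathcal S$ is an algebra.

**Proposition 4.2.** *Let $\tau$ be a field on $\mathcal X_U$ such that*
$$\int_{\{Z^*\le k\}}|\tau|^{p'}dm\le ck\quad(k\ge1),\qquad\int\tau\cdot D\psi\,dm=0\quad(\psi\in C_c^\infty(U)).$$
*If $\varphi\in\mathcal S$ vanishes outside $V$, then*
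$$\lim_{k\to\infty}\int_{\{Z^*\le k\}}\tau\cdot D\varphi\,dm=0 .$$

*Proof.* All integrals are over $\mathcal X_U$. Since $q>p-1$, summing over dyadic levels gives
$$\Big(\int_{\{Z^*>k\}}|\tau|^{p'}(Z^*)^{-q/(p-1)}dm\Big)^{1/p'}\le ck^{(p-1-q)/p}\qquad(k\ge1/2).\tag{4.2}$$
Taking $k=1/2$ shows that $F\mapsto\int\tau\cdot F\,dm$ is continuous for $\|\cdot\|_Z$.

Split $D\varphi=F_0+F_1$, where $F_0=\mathbf 1_{\{Z^*\le k\}}D\varphi$. By Lemma 4.1,
$$D\varphi=D\mathcal RF_0+D\mathcal RF_1,\qquad\int\tau\cdot D\mathcal RF_0\,dm=0.$$
Hence
$$
\int_{\{Z^*\le k\}}\tau\cdot D\varphi\,dm=\int_{\{Z^*\le k\}}\tau\cdot D\mathcal RF_1\,dm-\int_{\{Z^*>k\}}\tau\cdot D\mathcal RF_0\,dm .
$$
By the unweighted bound for $\mathcal R$, the first term on the right is at most $ck^{1/p'}\|F_1\|_{L^p(m)}=c\,e_\varphi(k)^{1/p}$ in absolute value.

For the second term we use (4.2), Lemma 4.1(ii) and the layer-cake formula. The $p$-th power of its absolute value is at most
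$$
ck^{p-1-q}\|F_0\|_Z^p\le ck^{p-1-q}\int_0^kl^{q-p}e_\varphi(l)\,dl=c\int_0^1t^{q-p}e_\varphi(kt)\,dt .
$$
The function $e_\varphi$ is bounded and $q-p>-1$, so this tends to zero by dominated convergence. ∎

### 4.2. A common majorant and the Picone estimate

Let $u$ and $v$ be two SOLA to (1.1). By Lemma 3.3 they are limits of solutions $u_j$ and $v_j$ with data $f_j,f_j'\in C_c^\infty(\Omega)$, both converging tightly to $\mu$.

Let $z_j\in|g|+W_0^{s,p}(\Omega)$ solve $\mathcal Lz_j=|f_j|+|f_j'|$, and put $Z_j=1+z_j$. By (c), $|u_j|\le z_j$ and $|v_j|\le z_j$. We pass to a subsequence along which Lemma 3.2 holds for all three sequences, and let $Z=\lim Z_j$. Define
$$
\begin{gathered}
a=\frac uZ,\qquad b=\frac vZ,\qquad\tau=\mathcal A(Du)-\mathcal A(Dv),\\
H=|Du|+|Dv|+|DZ|,\qquad E=Z^*(|Da|+|Db|).
\end{gathered}
$$
The same letters with index $j$ refer to $u_j,v_j,Z_j$. We have $|a|,|b|\le1$. By Lemma 3.2(iii), both $u$ and $v$ satisfy (2.3), so
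$$\int\tau\cdot D\psi\,dm=0\qquad\text{for }\psi\in C_c^\infty(\Omega).\tag{4.3}$$

Write $\varphi_*$ for the value of $\varphi$ at the endpoint where $Z$ is smaller, choosing the first endpoint in case of a tie. A direct computation gives
$$Z^*Da=Du-a_*DZ,\qquad Z^*Db=Dv-b_*DZ.\tag{4.4}$$
In particular $E\le2H$.

Fix a smooth nonincreasing function $h$ with $h=1$ on $(-\infty,1]$ and $h=0$ on $[2,\infty)$. Put $h_k=h(Z/k)$.

**Lemma 4.3.** *Let $U\Subset\Omega$. Then (4.1) holds for some $q_1>p-1$, and $Z^{q_1}\in L^1+L^\infty$. Moreover, for $k\ge1$ and $\varepsilon>0$,*
$$\int_{\mathcal X_U\cap\{Z^*\le k\}}H^p\,dm\le ck,\tag{4.5}$$
$$\int_{\mathcal X_U}|DZ|^{p-1}|Dh_k|\,dm\le c,\tag{4.6}$$
$$\int_{\mathcal X_U\cap\{E>\varepsilon H\}}\frac{H^p}{Z^*}\,dm\le c\,\varepsilon^{-\bar p}.\tag{4.7}$$

By (4.5), each dyadic level of $Z^*$ contributes a bounded amount to $\int H^p/Z^*\,dm$. The point of (4.7) is that the contributions from $\{E>\varepsilon H\}$ are summable.

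*Proof.* Fix $p-1<q_1<\min\{q_0,\kappa(p-1),p\}$. By Lemma 3.2(i), the sequence $Z_j^{q_1}$ is bounded in $L^1+L^\infty$. Its averages over balls of radius at least $r_U$ are therefore bounded. For smaller balls centered in $U$ we use Theorem 3.1. Since $Z_j\ge1$, we get $\mathcal M(Z_j^{q_1})\le cZ_j^{q_1}$ a.e. in $U$. Fatou's lemma gives the first two assertions.

Let $\vartheta\in C_c^\infty(\Omega;[0,1])$ equal $1$ on $U$, so that $\bar\vartheta\ge1/2$ on $\mathcal X_U$. Let $w$ be any of $u_j,v_j,Z_j$, and let $\varphi$ be bounded with $D\varphi\in L^p(m)$. Test the equation for $w$ with $\vartheta\varphi$. By (2.1), (2.4) and Lemma 3.2(iii),
$$\Big|\int\bar\vartheta\,\mathcal A(Dw)\cdot D\varphi\,dm\Big|\le c\|\varphi\|_\infty.\tag{4.8}$$
The choice $\varphi=T_{2k}(w)$ gives
$$\int_{\mathcal X_U\cap\{Z_j^*<2k\}}H_j^p\,dm\le ck,$$
and (4.5) follows by Fatou's lemma. The choice $w=Z_j$, $\varphi=h(Z_j/k)$ gives (4.6) in the same way, because $D\varphi$ is then a nonpositive multiple of $DZ_j$.

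For (4.7), consider
$$P_j=\mathcal A(Du_j)\cdot Da_j-\frac1p\,\mathcal A(DZ_j)\cdot D\big(|a_j|^p\big).$$
Since $|a_j|\le1$ and $|Da_j|\le H_j$, (4.8) gives $\int\bar\vartheta P_j\,dm\le c$. We claim that
$$P_j\ge c^{-1}\,\frac{H_j^{p-\bar p}\,\big(Z_j^*|Da_j|\big)^{\bar p}}{Z_j^*},\tag{4.9}$$
where the right-hand side is read as zero if $H_j=0$. We drop the index $j$ while proving this.

If $s=1$, homogeneity gives
$$P=Z^{-1}\big(\mathcal A(Du)-\mathcal A(aDZ)\big)\cdot(Du-aDZ),$$
and (4.9) follows from (2.2) and (4.4).

If $s<1$, both sides of (4.9) are symmetric in $(\xi,\eta)$, so we may assume $a(\xi)\ge a(\eta)$. Then
$$P=\int_{a(\eta)}^{a(\xi)}\big[J(Du)-J(t\,DZ)\big]\,dt .$$
For $t$ in the interval of integration,
$$Du-t\,DZ=Z(\xi)\,(a(\xi)-t)+Z(\eta)\,(t-a(\eta))\ge0 .$$
On one half of the interval this quantity is at least $Z^*|Da|/2$. So (2.2) gives (4.9) again.

The same argument applies to $b_j$. Adding the two estimates, we get
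$$\int_{\mathcal X_U}\frac{H_j^{p-\bar p}E_j^{\bar p}}{Z_j^*}\,dm\le c.$$
Fatou's lemma now gives (4.7). ∎

### 4.3. Testing with the difference of the solutions

**Lemma 4.4.** *For every nonnegative $\zeta\in C_c^\infty(\Omega)$,*
$$\int\bar\zeta\;\tau\cdot DT(u-v)\,dm+\int\overline{T(u-v)}\;\tau\cdot D\zeta\,dm=0.\tag{4.10}$$

*Proof.* Choose open sets with $\operatorname{supp}\zeta\subset V\Subset U\Subset\Omega$, and fix $q\in(p-1,q_1)$. All integrals below are over $\mathcal X_U$. Since $|\tau|\le cH^{p-1}$, (4.3) and (4.5) show that Proposition 4.2 applies to $\tau$.

*Step 1: the cut-offs $h_k$.* Suppose that $Z^*>4k$ and $Dh_k\ne0$. This can only happen if $s<1$, and then the smaller endpoint value of $Z$ is below $2k$. Hence
$$Z^*\le2|DZ|,\qquad H\le5Z^*\le10|DZ|.\tag{4.11}$$
Where $Z^*\le4k$ we use instead $|Dh_k|\le c|DZ|/k$. Together with (4.5) and (4.6), these bounds give
$$|Dh_k|\le c\,\mathbf 1_{\{Z^*>k\}}\frac H{Z^*},\qquad\int H^{p-1}|Dh_k|\,dm\le c.\tag{4.12}$$
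We also record the product rule
$$D(\varphi h_k)=h(Z^*/k)\,D\varphi+\varphi_*\,Dh_k.\tag{4.13}$$

*Step 2: the functions $\zeta$, $a$, $b$, $h_k$ and $T(u-v)h_k$ belong to $\mathcal S$.* For $s=1$, their weak differentiability is checked in Section 5.1. By (4.5),
$$\int_{\{Z^*>l\}}(H/Z^*)^p\,dm\le c\,l^{1-p}\qquad(l\ge1/2),$$
so all these functions have gradients in $L^p(\mathcal X_U,m)$.

For $\zeta$, it suffices to note that $\int(Z^*)^{p-1}|D\zeta|^p\,dm<\infty$.

For $a$, we split according to whether $E\le\varepsilon H$ and get
$$e_a(l)\le c\,\varepsilon^p+c\int_{\{Z^*>l,\ E>\varepsilon H\}}\frac{H^p}{Z^*}\,dm .$$
By (4.7) the last integral tends to zero as $l\to\infty$. Since $\varepsilon$ is arbitrary, $a\in\mathcal S$. Likewise $b\in\mathcal S$.

For $h_k$ and $l>4k$, (4.11) gives
$$e_{h_k}(l)\le c\int_{\{Z^*>l\}}|DZ|^{p-1}|Dh_k|\,dm,$$
which tends to zero by (4.6).

Finally, (4.13) gives $|D(T(u-v)h_k)|\le\mathbf 1_{\{Z^*\le2k\}}H+|Dh_k|$. So this function also belongs to $\mathcal S$.

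*Step 3: two identities.* Put
$$\varphi_1=\zeta\,(a-b),\qquad\varphi_2=\zeta\,T(u-v).$$
By Step 2, the functions $\varphi_1$, $\varphi_1h_k$ and $\varphi_2h_k$ belong to $\mathcal S$. By (4.5), (4.12) and (4.13), $\tau\cdot D(\varphi_ih_k)$ is integrable. Proposition 4.2 therefore says that its integral is zero:
$$\int h(Z^*/k)\,\tau\cdot D\varphi_i\,dm=-\int(\varphi_i)_*\,\tau\cdot Dh_k\,dm,\qquad i=1,2.\tag{4.14}$$
Proposition 4.2 also applies to $\varphi_1$ itself. Hence, as $k\to\infty$,
$$\int h(Z^*/k)\,\tau\cdot D\varphi_1\,dm=-\int_1^2h'(t)\int_{\{Z^*\le kt\}}\tau\cdot D\varphi_1\,dm\,dt\longrightarrow0.$$
Combining this with (4.14) for $i=1$, we obtain
$$\int\zeta_*(a_*-b_*)\,\tau\cdot Dh_k\,dm\longrightarrow0.\tag{4.15}$$

*Step 4: the fluxes agree.* By homogeneity, (4.4) and (2.2),
$$\tau=\big(J(a_*)-J(b_*)\big)\mathcal A(DZ)+\varrho,\qquad|\varrho|\le cH^{p-1-\theta}E^\theta .$$
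Using (4.12), we get
$$\int|\varrho|\,|Dh_k|\,dm\le c\,\varepsilon^\theta+c\int_{\{Z^*>k,\ E>\varepsilon H\}}\frac{H^p}{Z^*}\,dm .$$
By (4.7), letting $k\to\infty$ and then $\varepsilon\to0$,
$$\int|\varrho|\,|Dh_k|\,dm\longrightarrow0.\tag{4.16}$$

Let $d\gamma_k=|DZ|^{p-1}|Dh_k|\,dm$. These measures have bounded mass by (4.6), and
$$-\mathcal A(DZ)\cdot Dh_k\ge c^{-1}|DZ|^{p-1}|Dh_k|.$$
So (4.15) and (4.16) give
$$\int\zeta_*\,(a_*-b_*)\big(J(a_*)-J(b_*)\big)\,d\gamma_k\longrightarrow0 .$$
For $t,t'\in[-1,1]$ and every $\varepsilon>0$,
$$|J(t)-J(t')|\le c\,\varepsilon^\theta+\varepsilon^{-1}(t-t')(J(t)-J(t')).$$
It follows that $\int\zeta_*|J(a_*)-J(b_*)|\,d\gamma_k\to0$. Using (4.16) once more, we conclude that
$$\int\zeta_*\,|\tau|\,|Dh_k|\,dm\longrightarrow0.\tag{4.17}$$

*Step 5: conclusion.* Since $|(\varphi_2)_*|\le\zeta_*$, (4.17) and (4.14) with $i=2$ give
$$\int h(Z^*/k)\Big[\bar\zeta\;\tau\cdot DT(u-v)+\overline{T(u-v)}\;\tau\cdot D\zeta\Big]dm\longrightarrow0 .$$
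The first term in the bracket is nonnegative by (3.2). The second is integrable by Lemma 3.2(iii). Monotone and dominated convergence give (4.10). ∎

### 4.4. Proof of Theorems 1.2 and 1.3

*Existence.* Solve (1.1) with a $1/j$-regularization of $\mu$ as datum. By Lemma 3.2, a subsequence of the solutions converges to a SOLA, which satisfies (2.3).

*Uniqueness.* Let $u$ and $v$ be as in Section 4.2, and let $\varepsilon>0$. By tightness there is $\zeta\in C_c^\infty(\Omega;[0,1])$ such that
$$\int(1-\zeta)(|f_j|+|f_j'|)\le\varepsilon\qquad\text{for all }j.$$
Test the difference of the equations for $u_j$ and $v_j$ with $(1-\zeta)T(u_j-v_j)$. This gives
$$\int(1-\bar\zeta)\,\tau_j\cdot DT(u_j-v_j)\,dm-\int\overline{T(u_j-v_j)}\;\tau_j\cdot D\zeta\,dm\le\varepsilon .$$
We pass to the limit by Fatou's lemma in the first integral and by Lemma 3.2(iii) in the second. After adding (4.10), the terms containing $D\zeta$ cancel, and
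$$\int_{\mathcal X}\tau\cdot DT(u-v)\,dm\le\varepsilon .$$
Since $\varepsilon$ is arbitrary, (3.2) gives $Du=Dv$ a.e. Hence $u=v$ by Lemma 3.2(iv).

*Continuity.* By compactness and uniqueness, any sequence of solutions in $g+W_0^{s,p}(\Omega)$ whose data converge tightly to $\mu$ converges in measure to $S(\mu,g)$.

Now let $\mu_j\to\mu$ tightly. Choose an $\varepsilon_j$-regularization $f_j$ of $\mu_j$, with $\varepsilon_j\le1/j$, such that
$$\big|\{|S(f_j,g)-S(\mu_j,g)|>1/j\}\big|\le1/j.$$
Then $f_j\to\mu$ tightly, and assertion 1 follows.

*Comparison.* Regularize $\mu$ and $\mu'$ with the same $\vartheta$ and $\rho$. Apply (c) and pass to the limit. ∎

## 5. The local case

### 5.1. The three remaining steps for $s=1$

*Proof of Lemma 3.2(ii) and (iv).* We already know that $u_j\to u$ a.e. By part (i) and (3.1),
$$|\{|Dw_j|>L\}|\le ck^{-\kappa(p-1)}+ckL^{-p},$$
so the gradients are bounded in measure on $\Omega$. Testing with $T_\varepsilon(u_i-u_j)$ gives
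$$\int_{\{|u_i-u_j|<\varepsilon\}}\big(\mathcal A(Du_i)-\mathcal A(Du_j)\big)\cdot D(u_i-u_j)\le c\,\varepsilon .$$
By (2.2), the set where $|Du_i|,|Du_j|\le L$, $|u_i-u_j|<\varepsilon$ and $|Du_i-Du_j|>\delta$ has measure at most $c(L,\delta)\,\varepsilon$. Thus $Du_j$ is Cauchy in measure, and a subsequence converges a.e. The weak convergence of $T_k(w_j)$ in $W_0^{1,p}(\Omega)$ identifies the limit as the generalized gradient of $u$. This proves (ii).

For (iv), put $w=u-g$, $w'=v-g$ and
$$\varphi_k=T_1\big(T_k(w)-T_k(w')\big)\in W_0^{1,p}(\Omega).$$
Since $Dw=Dw'$, we have
$$|D\varphi_k|\le|Dw|\,\mathbf 1_{\{k-1<|w|<k\}}+|Dw'|\,\mathbf 1_{\{k-1<|w'|<k\}}.$$
The right-hand side is bounded in $L^p$, by part (i) with $\beta=T_k-T_{k-1}$. It vanishes outside sets whose measure tends to zero. So $\varphi_k\rightharpoonup0$ in $W_0^{1,p}(\Omega)$. Since $\varphi_k\to T_1(u-v)$ a.e., we get $u=v$. ∎

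*Proof of Lemma 4.1.* Let $X_i$ be the horizontal vector fields. There are kernels $\Gamma_i$, smooth away from the origin and homogeneous of degree $1-Q$, such that
$$\varphi=\sum_i(X_i\varphi)*\Gamma_i$$
for every compactly supported $\varphi\in W^{1,p}(\mathbb G)$. In $\mathbb R^n$ they are constant multiples of $x_i|x|^{-n}$. For $Q\ge3$ they are right-invariant derivatives of the fundamental solution of the subLaplacian [Fol75].

The maps $F\mapsto X_l(F*\Gamma_i)$ are Calderón–Zygmund operators [Fol75]. They are therefore bounded on $L^p(\omega\,d\xi)$ for every Muckenhoupt weight $\omega\in A_p$, as is $\mathcal M$. See, for example, [AV14].

Extend $F$ by zero outside $U$, and take $\chi\in C_c^\infty(U)$ equal to $1$ on $V$. Set
$$\mathcal RF=\chi\sum_iF_i*\Gamma_i.$$
Then (i) holds. Since $U$ is bounded, $|F_i*\Gamma_i|\le c\,\mathcal MF$ on $U$. Hence $D\mathcal R$ is bounded on $L^p(\omega\,d\xi)$ for every $\omega\in A_p$, and in particular for $\omega=1$.

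By the Coifman–Rochberg theorem [CR80], whose proof uses only the doubling property, the weight
$$\omega=\big(\mathcal M(Z^{q_1})\big)^{q/q_1}$$
belongs to $A_1\subset A_p$. By (4.1) it is comparable to $Z^q$ on $U$. This gives the bound in (ii). The approximation statement follows because $C_c^\infty(U)$ is dense in $L^p(U,\omega\,d\xi)$, and $\mathcal R$ maps smooth compactly supported fields into $C_c^\infty(U)$. ∎

*Weak differentiability in Step 2 of Lemma 4.4.* In Section 4, the gradient of a smooth function of $(u,v,Z)$ is computed from the generalized gradients by the chain rule. We must check that this is the weak gradient in $U$ for $a$, $b$, $h_k$ and $T(u-v)h_k$.

The corresponding functions of $(u_j,v_j,Z_j)$ are uniformly bounded, and they converge a.e. together with their gradients. These gradients are at most $c(k)H_j/Z_j$. That quantity is bounded in $L^p(U)$, by the estimate following (4.8). The limits therefore lie in $W^{1,p}(U)$ and have the stated gradients. ∎

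### 5.2. Renormalized solutions and Green functions

*Proof of Corollary 1.4.* Existence is proved in [DMOP99]. Write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ does not charge sets of zero $p$-capacity and $\mu_s^\pm$ are concentrated on such a set.

We use the following characterization from [DMOP99, Definition 2.29 and Theorem 2.33]. A renormalized solution $u$ is finite quasi-everywhere, $T_k(u)\in W_0^{1,p}(\Omega)$, and
$$\mathcal L\,T_k(u)=\mathbf 1_{\{|u|<k\}}\,\mu_0+\lambda_k^+-\lambda_k^-.$$
Here $\lambda_k^\pm$ are nonnegative finite measures converging narrowly to $\mu_s^\pm$.

The first term on the right converges to $\mu_0$ in total variation. Narrowly convergent sequences of nonnegative measures are tight. Hence $\mathcal L\,T_k(u)\to\mu$ tightly as $k\to\infty$ along the integers. So $u$ is a SOLA, and $u=S(\mu,0)$ by Theorem 1.3. ∎

*Proof of Corollary 1.5.* The distributions $\mu_k=\mathcal L\,T_k(u)$ are nonnegative measures. Since $|DT_k(u)|\le|Du|$, dominated convergence gives $\mu_k\to\mu$ in distributions. By positivity, the $\mu_k$ have locally bounded mass and converge against $C_c(\Omega)$.

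Let $u\le k_0$ outside a compact set $C\subset\Omega$, and let $C'\subset\Omega$ be a compact neighborhood of $C$. Take $k>k_0$ and $\psi\in C_c^\infty(\Omega\setminus C')$. If $s=1$, then $\mathcal E(T_k(u),\psi)=\mathcal E(u,\psi)$. If $s<1$, the two integrands differ only when one endpoint lies in $\{u>k\}\subset C$ and the other lies outside $C'$. The kernel is bounded there, so
$$|\mathcal E(T_k(u),\psi)-\mathcal E(u,\psi)|\le c\,\|\psi\|_{L^1}\int_\Omega u^{p-1}.$$
In both cases $\mu_k\le\mu+c\,d\xi$ on $\Omega\setminus C'$. Thus $\mu_k\to\mu$ tightly, and $u=S(\mu,0)$. ∎

## References

[AAB19] B. Abdellaoui, A. Attar, R. Bentifour, On the fractional $p$-Laplacian equations with weight and general datum. *Adv. Nonlinear Anal.* 8 (2019).

[AH98] W. Allegretto, Y. X. Huang, A Picone's identity for the $p$-Laplacian and applications. *Nonlinear Anal.* 32 (1998).

[AV14] T. C. Anderson, A. Vagharshakyan, A simple proof of the sharp weighted estimate for Calderón–Zygmund operators on homogeneous spaces. *J. Geom. Anal.* 24 (2014).

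[BBG95] P. Bénilan, L. Boccardo, T. Gallouët, R. Gariepy, M. Pierre, J. L. Vázquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations. *Ann. Scuola Norm. Sup. Pisa* 22 (1995).

[BCZ22] M. Bonk, L. Capogna, X. Zhou, Green functions in metric measure spaces. arXiv:2211.11974.

[BDS16] M. Bulíček, L. Diening, S. Schwarzacher, Existence, uniqueness and optimal regularity results for very weak solutions to nonlinear elliptic systems. *Anal. PDE* 9 (2016).

[BF14] L. Brasco, G. Franzina, Convexity properties of Dirichlet integrals and Picone-type inequalities. *Kodai Math. J.* 37 (2014).

[BG89] L. Boccardo, T. Gallouët, Non-linear elliptic and parabolic equations involving measure data. *J. Funct. Anal.* 87 (1989).

[BGO96] L. Boccardo, T. Gallouët, L. Orsina, Existence and uniqueness of entropy solutions for nonlinear elliptic equations with measure data. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 13 (1996).

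[CDG93] L. Capogna, D. Danielli, N. Garofalo, An embedding theorem and the Harnack inequality for nonlinear subelliptic equations. *Comm. Partial Differential Equations* 18 (1993).

[CR80] R. R. Coifman, R. Rochberg, Another characterization of BMO. *Proc. Amer. Math. Soc.* 79 (1980).

[Dal96] A. Dall'Aglio, Approximated solutions of equations with $L^1$ data. Application to the $H$-convergence of quasi-linear parabolic equations. *Ann. Mat. Pura Appl.* 170 (1996).

[DHM00] G. Dolzmann, N. Hungerbühler, S. Müller, Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side. *J. Reine Angew. Math.* 520 (2000).

[DKP14] A. Di Castro, T. Kuusi, G. Palatucci, Nonlocal Harnack inequalities. *J. Funct. Anal.* 267 (2014).

[DMOP99] G. Dal Maso, F. Murat, L. Orsina, A. Prignet, Renormalized solutions of elliptic equations with general measure data. *Ann. Scuola Norm. Sup. Pisa* 28 (1999).

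[Fol75] G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups. *Ark. Mat.* 13 (1975).

[GIS97] L. Greco, T. Iwaniec, C. Sbordone, Inverting the $p$-harmonic operator. *Manuscripta Math.* 92 (1997).

[GJS25] D. Giovagnoli, D. Jesus, L. Silvestre, $C^{1+\alpha}$ regularity for fractional $p$-harmonic functions. arXiv:2509.26565.

[HKM06] J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*. Dover, 2006.

[Kar26] D. Kar, Optimal in tail Hölder estimates for weak solutions of the nonlocal parabolic $p$-Laplace equations on the Heisenberg group. arXiv:2602.10612.

[KKP17] J. Korvenpää, T. Kuusi, G. Palatucci, Fractional superharmonic functions and the Perron method for nonlinear integro-differential equations. *Math. Ann.* 369 (2017).

[KMS15] T. Kuusi, G. Mingione, Y. Sire, Nonlocal equations with measure data. *Comm. Math. Phys.* 337 (2015).

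[KV86] S. Kichenassamy, L. Véron, Singular solutions of the $p$-Laplace equation. *Math. Ann.* 275 (1986).

[KX96] T. Kilpeläinen, X. Xu, On the uniqueness problem for quasilinear elliptic equations involving measures. *Rev. Mat. Iberoamericana* 12 (1996).

[MPPP23] M. Manfredini, G. Palatucci, M. Piccinini, S. Polidoro, Hölder continuity and boundedness estimates for nonlinear fractional equations in the Heisenberg group. *J. Geom. Anal.* 33 (2023), Art. 77.

[MT26] D. Mukherjee, V. Tewary, Equivalence of weak and viscosity solutions for nonlocal $p$-Laplace type equations on the Heisenberg group. arXiv:2607.03122.

[Nys26] K. Nyström, Boundary Harnack inequalities for the fractional $p$-Laplacian in Reifenberg flat domains. arXiv:2610.21689.

[PP22] G. Palatucci, M. Piccinini, Nonlocal Harnack inequalities in the Heisenberg group. *Calc. Var. Partial Differential Equations* 61 (2022); arXiv:2207.04051.

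[PV23] N. C. Phuc, I. E. Verbitsky, Uniqueness of entire solutions to quasilinear equations of $p$-Laplace type. *Math. Eng.* 5 (2023).

[Sta65] G. Stampacchia, Le problème de Dirichlet pour les équations elliptiques du second ordre à coefficients discontinus. *Ann. Inst. Fourier* 15 (1965).

[TW02] N. S. Trudinger, X.-J. Wang, On the weak continuity of elliptic operators and applications to potential theory. *Amer. J. Math.* 124 (2002).
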